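# Which supports carry bounded layer heat potentials? The David–Semmes problem in parabolic space and in the Heisenberg groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the caloric Riesz transform is $L^2$ bounded on an Ahlfors regular measure of any integer codimension. We prove that the measure is parabolically uniformly rectifiable if and only if it has no weak tangent of two explicit degenerate types. In codimension one the operator is the gradient of the single layer heat potential, and there we also obtain a square function estimate with no further geometric hypothesis. The same proof applies in every Heisenberg group: boundedness of the Riesz transform on a regular set of codimension one implies the strong geometric lemma and rectifiability.

## 1. Introduction

Dalla Riva and Luzzini [4] study how the layer heat potentials depend on their support, for cylinders of class $C^{1,\alpha}$. Their operators $V_{l,\phi}$ are the components of the singular integral $T$ whose kernel is the spatial gradient of the heat kernel. The double layer operator and the normal derivative of the single layer are built from $T$ and the normal field. Behind any such theory lies a basic question: on which supports is $T$ bounded at all? This is the caloric form of the David–Semmes problem [5].

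### Setting

Following [9], let $\mathbb G=\mathbb R^n\times\mathbb R$, with points $X=(x,t)$ and $Y=(y,s)$, and put
$$XY=(x+y,\;t+s+\eta(x,y)),\qquad D_rX=(rx,r^2t),\qquad \|X\|=(|x|^4+16t^2)^{1/4}.$$
The metric is $d(X,Y)=\|Y^{-1}X\|$, and $B_R=B(0,R)$. The horizontal gradient is defined by $v\cdot\nabla f(X)=\frac{d}{du}f(X\cdot(uv,0))|_{u=0}$. Fix an integer $k\le n-1$ and put $m=k+2$. We treat two cases.

* **(P) Parabolic space.** Here $\eta=0$, $k\ge0$ and $\mathcal K(X)=x\,t^{-(m+1)/2}e^{-|x|^2/4t}\mathbf 1_{t>0}$. For $k=n-1$ this is a multiple of the gradient of the heat kernel.
* **(H) The Heisenberg group $\mathbb H^q$.** Here $n=2q$, $\eta$ is half the standard symplectic form, $k\ge1$ and $\mathcal K=\nabla\|X\|^{1-m}$. For $k=n-1$ this is a multiple of the gradient of the fundamental solution of the sub-Laplacian.

A measure $\mu$ with support $E$ is *regular* if $C_0^{-1}r^m\le\mu(B(X,r))\le C_0r^m$ for all $X\in E$ and $r>0$. We say that *$T$ is bounded* if the operators
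$$T_uf(X)=\int_{d(X,Y)>u}\mathcal K(Y^{-1}X)f(Y)\,d\mu(Y),\qquad u>0,$$
are uniformly bounded on $L^2(\mu)$.

A *vertical plane* is a set $P=(p+V)\times\mathbb R$ with $\dim V=k$. Put
$$\beta(X,r)^2=\inf_P\,r^{-m-2}\int_{B(X,r)}\operatorname{dist}(Y,P)^2\,d\mu(Y).$$
As in [11, 9], $\mu$ is *uniformly rectifiable* (UR) if it satisfies the strong geometric lemma
$$\int_0^R\!\!\int_{B(Z,R)}\beta(X,r)^2\,d\mu(X)\frac{dr}r\le CR^m\qquad(Z\in E,\ R>0).\tag{1}$$

### Previous results

In case (P) with $k=n-1$, $T$ is bounded on regular Lip(1,1/2) graphs (Lewis–Murray [14], Hofmann [10]) and on all UR sets [1].

In Euclidean space the converse is due to Mattila–Melnikov–Verdera [15] in dimension one and to Nazarov–Tolsa–Volberg [17] in codimension one. The preprint [18] claims the remaining dimensions.

In cases (P) and (H) the following was known about the converse.

* Hoffman and Jaye [9] proved (1) assuming that *all* admissible singular integrals are bounded. In (P), and in (H) for $k<q$, they need a condition (HSDC) that excludes certain product measures. Their Conjecture 1.3 states that $T$ alone suffices under HSDC in case (P) with $k=n-1$.
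* For $T$ alone in case (P), Hoffman [7] proved (1) for Lip(1,1/2) graphs with small constant. Hoffman, Hyde and Mourgoglou [8] extended this to sets bilaterally approximated by unions of planes.
* A forthcoming proof by Hoffman of the codimension one conjecture is announced in [20]. I have not seen it. The conjecture follows from Theorem A, but I claim no priority for it.
* In $\mathbb H^1$, $T$ can be unbounded on intrinsic Lipschitz graphs [2]. I know of no earlier result in case (H) that deduces (1) or rectifiability from $T$ alone.

### Results

Put $\mu_{X,r}(S)=r^{-m}\mu(X\cdot D_rS)$. A *weak tangent* of $\mu$ is a vague limit of measures $\mu_{X_j,r_j}$ with $X_j\in E$ and $r_j>0$. Call a regular measure *degenerate* if either

* its support is $W\times F$, where $F\subset\mathbb R$ and $W$ is a linear subspace with $\dim W>k$ on which $\eta$ vanishes; or
* in case (P), its support lies in the time slice $\mathbb R^n\times\{0\}$.

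Both types obstruct the converse. The counterexamples in [9] are of the first type, and $T=0$ for every measure of the second type.

**Theorem A.** *Let $\mu$ be regular and let $T$ be bounded. Then $\mu$ is UR if and only if it has no degenerate weak tangent.*

For the layer heat potential we can drop the hypothesis on tangents. Say that $B(X,r)$ has a *$\lambda$-hole* if it contains two simultaneous points $(y,s)\in E$ and $(y',s)$ with $\operatorname{dist}((y',s),E)>\lambda r$.

**Theorem B.** *In case (P) with $k=n-1$, let $\mu$ be regular and let $T$ be bounded. For every $\lambda>0$, estimate (1) holds with the integral restricted to those $(X,r)$ for which $B(X,r)$ has a $\lambda$-hole. The constant depends only on $n$, $C_0$, $\lambda$ and the bound for $T$.*

On a Lip(1,1/2) graph, every ball has a $\lambda$-hole for a fixed $\lambda$. Together with [10, 11], Theorem B therefore shows that $T$ is bounded on such a graph exactly when its half-order time derivative is in parabolic BMO, whatever the Lipschitz constant.

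**Theorem C.** *In $\mathbb H^q$, let $q\le k\le 2q-1$, let $\mu$ be regular and let $T$ be bounded. Then (1) holds, with a constant depending only on $q$, $C_0$ and the bound for $T$. If $k=2q-1$, then $\mu$-almost all of $E$ is covered by countably many intrinsic $C^1$ hypersurfaces.*

I do not claim that (1) implies boundedness of $T$, beyond the case proved in [1].

### Method

The antisymmetric part of $T$ defines a nonlocal Dirichlet form. Testing it with the height above a plane gives a decay estimate of De Giorgi–Allard type (Section 4). The error is linear in a square-summable quantity, which produces the exponent 2 in (1).

The decay estimate needs almost constant density, and $T$ does not see variations of the density in $t$. Section 5 shows geometrically that such variations are rare.

Several ideas are borrowed. Reflectionless measures come from [12], almost orthogonal test functions from [17], and the touching argument from work such as [19]. The blow-up of normalized heights is in the spirit of [13, 9]. I know [18] only from the accounts in [7, 9], which say that it also uses such a blow-up. It may overlap with the Euclidean counterparts of Sections 3, 4 and 7.

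## 2. Preliminaries

### The kernel

In case (H),
$$v\cdot\mathcal K(X)=(1-m)\|X\|^{-m-3}\big(|x|^2x\cdot v+8t\,\eta(x,v)\big),$$
and the last term is even under $X\mapsto X^{-1}=-X$. So in both cases the kernel of $T_u-T_u^*$ is a nonzero constant times the truncation of
$$K(X,Y)=(x-y)\,\kappa(X,Y),\qquad \kappa(X,Y)=\kappa(Y^{-1}X),$$
where
$$\kappa(X)=|t|^{-(m+1)/2}e^{-|x|^2/4|t|}\ \text{ in (P)},\qquad \kappa(X)=|x|^2\|X\|^{-m-3}\ \text{ in (H)}.$$
The function $\kappa$ is even, nonnegative, smooth off the origin and homogeneous of degree $-m-1$. Hence [6, Chapter 1]
$$\kappa(X,Y)\lesssim d(X,Y)^{-m-1},\qquad|\kappa(X,Y)-\kappa(X',Y)|\lesssim\frac{d(X,X')}{d(X,Y)^{m+2}}\tag{2}$$
whenever $d(X,X')\le d(X,Y)/2$. The kernel $K$ satisfies the same bounds with $m-1$ in place of $m$.

Let $d_0(X,Y)=|t-s|^{1/2}$ in (P) and $d_0(X,Y)=|x-y|$ in (H). This is a pseudometric with $d_0\le d$, and $\kappa\ge c(\lambda)d^{-m-1}$ wherever $d_0\ge\lambda d$.

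Call $\mu$ *thick* if, for some $c_0>0$, every closed ball $\overline B(X,r)$ with $X\in E$ contains a point $Y\in E$ with $d_0(X,Y)\ge c_0r$.

Thickness is automatic in (H), and in (P) when $k=n-1$. Indeed, in these cases $\{Y\in B_1:d_0(0,Y)\le\lambda\}$ is covered by $C\lambda^{1-m}$ balls of radius $\lambda$, so it has measure $O(\lambda)$.

In Sections 2–7 all measures denoted $\mu$, $\mu_j$, $\mu'$ are regular and thick with fixed constants, and implicit constants may depend on $n,C_0,c_0$. We use the following standard facts. The measures in this class with $0\in E$ form a vaguely compact set. Vague convergence implies local Hausdorff convergence of the supports. A weak tangent of a weak tangent is a weak tangent.

Put
$$[f]_S^2=\iint_{S\times S}\frac{|f(X)-f(Y)|^2}{d(X,Y)^{m+1}}\,d\mu\,d\mu,\qquad[f]=[f]_{\mathbb G}.$$

**Lemma 1.** $[f]^2\lesssim\iint\kappa(X,Y)|f(X)-f(Y)|^2\,d\mu\,d\mu$.

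*Proof.* Let $r=d(X,Y)$. Pairs with $d_0(X,Y)\ge c_0r/2$ are controlled directly.

For any other pair, thickness gives a ball of radius $c_0r/4$, centred on $E$, whose points $Z$ satisfy $c_0r/4\le d_0\le d\le3r$ relative to both $X$ and $Y$. Averaging over this ball bounds $r^{-m-1}|f(X)-f(Y)|^2$ by a constant times
$$r^{-m}\int_{d(X,Z)\approx r}\kappa(X,Z)|f(X)-f(Z)|^2\,d\mu(Z)$$
plus the same term with $Y$ in place of $X$. For fixed $X$ and $Z$, the integral of $d(X,Y)^{-m}$ over $\{Y:d(X,Y)\approx d(X,Z)\}$ is bounded. Fubini's theorem finishes the proof. ∎

### The excess

For a vertical plane $P$, let $\mathcal L_P$ be its Lebesgue measure. Let $N_P(X)=x-\pi_Px$, where $\pi_P$ is the orthogonal projection onto $p+V$. Then $|N_P|=\operatorname{dist}(\cdot,P)$. For $X\in E$ define
$$e(X,r)^2=\min_P\ r\int\frac{|N_P(Y)|^2}{(r+d(X,Y))^{m+3}}\,d\mu(Y).$$
Clearly $\beta\lesssim e\lesssim1$, and
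$$e(X,r)\approx_Le(X',r')\quad\text{if }d(X,X')\le Lr\text{ and }L^{-1}\le r/r'\le L.\tag{3}$$
Only planes meeting $B(X,Cr)$ compete in the minimum, and their tails are uniformly small. So $e$ is continuous under convergence of $(\mu,X,r)$. By lower regularity, points of $E\cap B(X,Lr)$ lie within $C_L\,e(X,r)^{2/(m+2)}r$ of a minimizing plane.

**Lemma 2.** *Let $0\in E$ and $\int_{B_1}(|N_P|^2+|N_{P'}|^2)\,d\mu\le\varepsilon^2$, with $\varepsilon$ small. Then $|N_P(Y)-N_{P'}(Y)|\lesssim\varepsilon(1+|y|)$ for all $Y$.*

*Proof.* Let $a$ be a component of the affine map $y\mapsto N_{P'}(\pi_Py)$, and let $M=|a(0)|+|\nabla a|$. Then $|a|\le|N_P|+|N_{P'}|$ and $\nabla a\in V$.

Suppose $M>0$. For $\lambda<1/2$ consider the set $\{Y\in B_1:|N_P|\le\lambda,\ |a|\le\lambda M\}$. It is empty if $|\nabla a|\le M/4$. Otherwise it lies within $C\lambda$ of a coset of a homogeneous subgroup of dimension $m-1$, so its measure is $O(\lambda)$.

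Fix $\lambda$ so that this measure is at most $\mu(B_1)/3$. For small $\varepsilon$, Chebyshev's inequality gives the same bound for $B_1\cap\{|N_P|>\lambda\}$. Thus $|a|>\lambda M$ on a third of $B_1$, and $M\lesssim\varepsilon$.

The two planes have equal dimension, so their linear projections differ by $O(\varepsilon)$. Evaluating at $y=\pi_P0$ controls the constant term. ∎

### Cubes

We use Christ–David cubes [3]. Generation $j$ is a partition of $E$ into cubes with $\ell(Q)=2^{-j}$, the partitions are nested, and
$$E\cap B(X_Q,c\ell(Q))\subset Q\subset B(X_Q,\ell(Q)).$$
Inclusions between cubes refer to descendants. Put $e(Q)=e(X_Q,\ell(Q))$, choose a minimizing plane $P_Q$, and write $N_Q=N_{P_Q}$.

Numbers $a_Q\ge0$ are *Carleson* if $\sum_{Q\subset S}a_Q\mu(Q)\le C\mu(S)$ for every cube $S$. If $e(Q)^2$ is Carleson, then (1) holds.

We use the following principle twice. Let finitely many functions $f_Q$, in $L^2$ of some measure, be supported in $B(X_Q,L\ell(Q))$. Then
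$$\sum_{Q':\,\ell(Q')=2^{-i}\ell(Q)}|\langle f_Q,f_{Q'}\rangle|^2\lesssim2^{-i}\ \text{ for all }Q,\ i\ge0\quad\Longrightarrow\quad\sum_Q|\langle g,f_Q\rangle|^2\lesssim_L\|g\|_2^2.\tag{4}$$
Indeed, each $Q'$ interacts with boundedly many cubes of each coarser generation. By Cauchy–Schwarz, the part of the Gram matrix with generation gap $i$ has norm $O(2^{-i/2})$. So the Gram matrix is bounded.

## 3. The Dirichlet form

A *test function* is a compactly supported Lipschitz function $f$ with $\int f\,d\mu=0$. Put
$$\|h\|_\mu^2=\int|h(Y)|^2(1+\|Y\|)^{-m-3}\,d\mu(Y).$$
Let $\mathcal H_\mu$ consist of those $h$ with $\|h\|_\mu<\infty$ and $[h]_{B_R}<\infty$ for all $R$. For $h\in\mathcal H_\mu$ and a test function $f$, define
$$\mathcal E^R(h,f)=\frac12\iint_{B_R\times B_R}\kappa(X,Y)\big(h(X)-h(Y)\big)\big(f(X)-f(Y)\big)\,d\mu\,d\mu$$
and $\mathcal E=\lim_{R\to\infty}\mathcal E^R$. If $f$ is supported in $B_L$ and $R\ge2L\ge2$, then the mean zero condition, (2) and Cauchy–Schwarz give
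$$\begin{aligned}(\mathcal E-\mathcal E^R)(h,f)&=\int_{Y\notin B_R}\int f(X)\Big(\kappa(X,Y)h(X)-\big(\kappa(X,Y)-\kappa(0,Y)\big)h(Y)\Big)\,d\mu(X)\,d\mu(Y)\\&=O_L\big(R^{-1/2}\|f\|_2\|h\|_\mu\big).\end{aligned}\tag{5}$$
The integral converges absolutely, so the limit exists and does not depend on the centre of the balls. Thus $\mathcal E$ is compatible with left translations and dilations.

Let $\Lambda f=(\mathcal E(x_i,f))_{i=1}^n$. Call $\mu$ *reflectionless* if $\Lambda=0$. Define the scale invariant quantities
$$\omega(X,r)=r^{-(m+1)/2}\sup\{|\Lambda f|:\ f\text{ a test function supported in }B(X,r),\ [f]\le1\},$$
$$\Omega(X,r)^2=\sum_{i\ge0}2^{-i}\omega(X,2^ir)^2,\qquad\Omega(Q)=\Omega(X_Q,2\ell(Q)).$$
Then $\Omega(X,\ell(Q))\lesssim\Omega(Q)$ for $X\in Q$. Boundedness of $T$ is used only in the next lemma.

**Lemma 3.** *If $T$ is bounded, then $\Omega(Q)^2$ is Carleson.*

*Proof.* Put $B_Q=B(X_Q,4\ell(Q))$ and $\omega(Q)=\omega(X_Q,4\ell(Q))$. Fix a cube $S$. For finitely many $Q\subset S$, take test functions $f_Q$ supported in $B_Q$ with $[f_Q]^2\le1/\ell(Q)$.

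Jensen's inequality gives $\int_{B_Q}|f-\operatorname{avg}_{B_Q}f|^2d\mu\lesssim\ell(Q)[f]^2_{B_Q}$. Hence $\|f_Q\|_2\lesssim1$ and
$$|\langle f_Q,f_{Q'}\rangle|^2\lesssim\ell(Q')[f_Q]_{B_{Q'}}^2.$$
The balls of one generation have bounded overlap, so (4) applies.

Let $B^*=B(X_S,10\ell(S))$. Antisymmetry of $K$ and (2) give
$$\Lambda f_Q=c\lim_{u\to0}\langle(T_u-T_u^*)\mathbf 1_{B^*},f_Q\rangle+O\big(\mu(Q)^{1/2}\ell(Q)/\ell(S)\big).$$
Therefore $\sum|\Lambda f_Q|^2\le C\mu(S)$. Taking suprema shows that $\omega(Q)^2$ is Carleson, and in particular bounded.

If $Q^{(i)}$ is the $i$-th ancestor of $Q$, it follows that $\sum_{Q\subset S}\omega(Q^{(i)})^2\mu(Q)\le C(1+i)\mu(S)$. Finally, $\Omega(Q)^2\lesssim\sum_i2^{-i}\omega(Q^{(i)})^2$. ∎

**Lemma 4 (Caccioppoli inequality).** *Let $0\in E$, let $L\ge1$, and let $h\in\mathcal H_\mu$ be locally Lipschitz. Suppose $|\mathcal E(h,f)|\le w[f]$ for all test functions $f$ supported in $B_{2L}$. Then $[h]_{B_L}\lesssim_L\|h\|_\mu+w$.*

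*Proof.* Take a Lipschitz cutoff $\zeta$ equal to 1 on $B_L$ and supported in $B_{2L}$. After subtracting a constant of size $O_L(\|h\|_\mu)$ from $h$, the function $f=h\zeta^2$ is a test function. With $g=h\zeta$,
$$(g(X)-g(Y))^2=(h(X)-h(Y))(f(X)-f(Y))+h(X)h(Y)(\zeta(X)-\zeta(Y))^2.$$
Multiply by $\kappa$ and integrate over $B_{4L}\times B_{4L}$. The last term contributes $O_L(\|h\|_\mu^2)$. So does the integral of $\kappa\,(g(X)-g(Y))^2$ over all remaining pairs. Lemma 1 and (5) give
$$[g]^2\lesssim_L\|h\|_\mu^2+w[f].$$
Since $[f]\lesssim_L[g]+\|h\|_\mu$ and $[g]<\infty$, we can absorb $[g]$. ∎

**Lemma 5 (limits).** *Let $\mu_j\to\mu$, with $0$ in the supports. Suppose that $\|h_j\|_{\mu_j}$, and $[h_j]_{B_L}$ computed with $\mu_j$, are bounded in $j$ for each $L$. Then along a subsequence $h_j\mu_j\to h\mu$ with $h\in\mathcal H_\mu$. If also $|\mathcal E_{\mu_j}(h_j,f)|\le o_L(1)[f]$ for all $\mu_j$-test functions $f$ supported in $B_L$, for each $L$, then $\mathcal E_\mu(h,\cdot)=0$.*

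*Proof.* Weighted $L^2$ norms are lower semicontinuous under vague convergence, by duality. Apply this to $h_j\mu_j$ and, off the diagonal, to $(h_j(X)-h_j(Y))\,\mu_j\times\mu_j$. This proves the first claim.

Let $f$ be a test function for $\mu$, and let $\zeta$ be a fixed bump at $0$. Then $f_j=f-c_j\zeta$ is a test function for $\mu_j$, for suitable $c_j\to0$, and $[f_j]$ is bounded.

Take $R$ large with $\mu(\partial B_R)=0$. By Cauchy–Schwarz, pairs with $d(X,Y)<\lambda$ contribute $O_R(\lambda^{1/2})$ to $\mathcal E^R_{\mu_j}(h_j,f_j)$, uniformly in $j$ and also in the limit. After a continuous cutoff of the diagonal, the rest converges by vague convergence. The tails are uniformly small by (5). Thus $\mathcal E_\mu(h,f)=\lim\mathcal E_{\mu_j}(h_j,f_j)=0$. ∎

Taking $h_j=x_i$, we see that $\mu$ is reflectionless whenever $\Omega_{\mu_j}(0,1)\to0$.

**Lemma 6 (Liouville theorem).** *Let $\mu=c\mathcal L_P$ with $P=V\times\mathbb R$. If $h\in\mathcal H_\mu$ and $\mathcal E(h,\cdot)=0$, then $h$ is an affine function of $x$.*

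*Proof.* Call such an $h$ a solution. The plane $P$ is a subgroup, and $\mathcal L_P$ is invariant under its left and right translations. Left translates and dilates of solutions are solutions. Averaging left translates against an approximate identity, we may assume that $h$ is smooth.

Say that $h$ has growth $\gamma$ if $\|h\circ D_R\|_\mu=O(R^\gamma)$ for $R\ge1$. Every solution has growth $3/2$, and growth $\gamma<-m/2$ forces $h=0$.

Let $h$ be a smooth solution of growth $\gamma\le3/2$. Lemma 4, applied to $h\circ D_R$, gives $[h]^2_{B_R}=O(R^{m-1+2\gamma})$. For $G\in P$ put $\Delta_Gh(Z)=h(ZG)-h(Z)$. Comparing both values with the mean of $h$ over $B(Z,\|G\|)$ gives, for large $R$,
$$\int_{B_R}|\Delta_Gh|^2\,d\mu\le C_G[h]^2_{B_{2R}}=O(R^{m+2(\gamma-1/2)}).$$
Summing over annuli shows that $\Delta_Gh$ has growth $\gamma-1/2$.

If $G=(0,s)$, or if $h$ is independent of $t$, then $h(ZG)=h(GZ)$. In these cases $\Delta_Gh$ is again a solution, and we can iterate.

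It follows that all $t$-differences of some fixed order vanish. So, unless $h=0$, we have $h=\sum_{i\le p}h_i(x)t^i$ with $h_p\ne0$. The function $p!\,h_p=\Delta_{(0,1)}^ph$ is a solution independent of $t$. By the same iteration it is a polynomial, say of degree $p'$. Then $\int_{B_R}h^2d\mu\ge cR^{m+4p+2p'}$ for large $R$. Growth $3/2$ gives $4p+2p'\le3$, so $p=0$ and $p'\le1$. ∎

## 4. Decay of the excess

Put $|f|_r=r\operatorname{Lip}f+\sum_{i\le3}r^i\sup|\nabla^if|$. For $A\ge1$, call a cube $Q$ *$A$-rough* if there is $f\in C_c^\infty(B(X_Q,A\ell(Q)))$ with
$$|f|_{\ell(Q)}\le1,\qquad\int f\,d\mathcal L_{P_Q}=0,\qquad\Big|\int f\,d\mu\Big|\ge\ell(Q)^m/A.$$

**Lemma 7.** *Let $Q_j\ni0$ be a cube for $\mu_j$ with $\ell(Q_j)=1$ and $e(Q_j)\to0$. Suppose that $Q_j$ is not $A_j$-rough, where $A_j\to\infty$. Then along a subsequence $P_{Q_j}\to P\ni0$ and $\mu_j\to c\mathcal L_P$ with $c>0$.*

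*Proof.* Pass to limits $P$ and $\mu$. Let $f\in C_c^\infty$ have zero $\mathcal L_P$-integral. Subtracting $o(1)$ times a fixed bump gives it zero $\mathcal L_{P_{Q_j}}$-integral. Since $Q_j$ is not $A_j$-rough, $\int f\,d\mu=0$. Hence $\mu$ is a multiple of $\mathcal L_P$. ∎

**Proposition 8.** *There is $A=A(n,C_0,c_0)$ with the following property. If $Q$ is not $A$-rough, $e(Q)\le1/A$, $X\in Q$ and $r=\ell(Q)$, then*
$$e(X,r/2)^2\le\tfrac34\,e(X,r)^2+A\,\Omega(X,r)^2.$$

*Proof.* Suppose not, and take a counterexample $\mu_j,Q_j$ for $A=j$, normalized so that $X=0$ and $r=1$. Put $e_j=e_{\mu_j}(0,1)$. By (3), $e_j>0$, $e_j\to0$ and
$$\Omega_{\mu_j}(0,1)/e_j\to0.$$
Let $P_j$ minimize $e_{\mu_j}(0,1)$, and let $\Pi_j$ be the projection onto its direction space. By Lemmas 7 and 2 we may assume that $P_j\to P=V\times\mathbb R$ and $\mu_j\to\mu=c\mathcal L_P$.

The vector function $h_j=N_{P_j}/e_j$ satisfies
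$$\|h_j\|_{\mu_j}=1,\qquad\mathcal E_{\mu_j}(h_j,f)=(I-\Pi_j)\Lambda_{\mu_j}f/e_j.$$
So $|\mathcal E_{\mu_j}(h_j,f)|\le o_L(1)[f]$ for test functions supported in $B_L$. Lemma 4 bounds $[h_j]_{B_L}$. By Lemmas 5 and 6, along a subsequence $h_j\mu_j\to a\mu$ for an affine map $a:V\to V^\perp$. Extend $a$ to be constant along $V^\perp$, and put $a_j=(I-\Pi_j)\circ a\circ\Pi_j$. Then $a_j\to a$.

We claim that $g_j=h_j-a_j$ satisfies $\int_{B_L}|g_j|^2d\mu_j\to0$ for every $L$. For $\lambda<1$, let $\bar g_j(Z)$ be the $\mu_j$-average of $g_j$ with weight $(\lambda-d(Z,\cdot))_+$. Then
$$\int_{B_L}|g_j-\bar g_j|^2d\mu_j\lesssim\lambda[g_j]^2_{B_{L+1}}\le C_L\lambda.$$
Since $g_j\mu_j\to0$ and the weights are equicontinuous, $\bar g_j\to0$ uniformly on $B_L\cap\operatorname{supp}\mu_j$. This proves the claim.

The set $\{N_{P_j}=e_ja_j\}$ is a vertical plane, and the distance to it is at most $e_j|g_j|$. Hence
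$$\frac{e_{\mu_j}(0,1/2)^2}{e_j^2}\le\frac12\int\frac{|g_j|^2\,d\mu_j}{(1/2+\|Y\|)^{m+3}}.$$
The integral over $B_L$ tends to zero. The integral over the complement is at most $\big(\frac{1+L}{1/2+L}\big)^{m+3}(1+CL^{-1/2})^2$, because $\|h_j\|_{\mu_j}=1$ and $a_j$ grows linearly. Letting $L\to\infty$ shows that the upper limit of the left side is at most $1/2$. But the left side exceeds $3/4$, a contradiction. ∎

## 5. Rough cubes are rare

A *tree* with top $Q_0$ is a family of subcubes of $Q_0$ that contains all ancestors of its members up to $Q_0$. The next result does not involve $T$.

**Proposition 9.** *For each $A\ge1$ there are $\varepsilon_A>0$ and $C_A$ with the following property. If a tree $\mathcal T$ with top $Q_0$ satisfies $\sum_{Q\in\mathcal T}e(Q)^2\mathbf 1_Q\le\varepsilon^2$ with $\varepsilon\le\varepsilon_A$, then*
$$\sum_{Q\in\mathcal T,\ Q\ A\text{-rough}}\mu(Q)\le C_A\,\mu(Q_0).$$

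*Proof.* We build an area measure $\sigma$ that is close to $\mathcal L_{P_Q}$ at every $Q\in\mathcal T$, and then use orthogonality in $L^2(\sigma)$. Constants may depend on $A$, but not on $\varepsilon$. We write $\sigma(f)$ for $\int f\,d\sigma$.

We may assume that $\mathcal T$ is finite and $\ell(Q_0)=1$. Put $r_j=2^{-j}$ and $a=10A$. Let $\mathcal T_j$ be the cubes of $\mathcal T$ of size $r_j$, and let $U_j(b)$ be the open $br_j$-neighbourhood in $\mathbb G$ of their union. Note that $U_{j+1}(2b)\subset U_j(b)$.

Using translates and dilates of fixed bumps, choose smooth functions with values in $[0,1]$, and with the natural derivative bounds at scale $r_j$, as follows.

* $\psi_j$ equals 1 on $U_j(2a)$ and is supported in $U_j(3a)$.
* For $Q\in\mathcal T_j$, $\chi_Q$ is supported in $B(X_Q,6ar_j)$, and $\sum_{Q\in\mathcal T_j}\chi_Q=1$ on $U_j(4a)$.

On $U_j(4a)$ define, with sums over $Q\in\mathcal T_j$,
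$$N_j=\sum\chi_QN_Q,\qquad b_j=\sum N_Q\cdot\nabla\chi_Q,\qquad\sigma_j=(1+b_j)\sum\chi_Q\mathcal L_{P_Q}.$$
The factor $1+b_j$ cancels a first-order error.

*Step 1: one scale.* Rescale so that $r_j=1$. Let $S\in\mathcal T_j\cup\mathcal T_{j+1}$, $P=P_S$ and $e=e(S)$. We claim that, for $f$ supported in $O=B(X_S,6a)\cap U_j(4a)$,
$$\sigma_j(f)=\int(f-N_j\cdot\nabla f)\,d\mathcal L_P+O(e^2\|f\|_{C^2})=\mathcal L_P(f)+O(e\|f\|_{C^2}).\tag{6}$$
Here $C^2$ refers to horizontal derivatives.

Only boundedly many $Q\in\mathcal T_j$ are involved. For each of them, (3) and Lemma 2 give $|N_Q-N_P|\lesssim e\,(1+d(\cdot,X_S))$. Since $\sum\nabla\chi_Q=0$, both $b_j$ and $N_j-N_P$ are $O(e)$ in $C^2(O)$. In particular $\sigma_j\ge0$.

The map $Z\mapsto Z\cdot(-N_Q(Z),0)$ is a bijection from $P$ onto $P_Q$. It projects the spatial variable orthogonally and shifts $t$ by a function of the spatial variable. So its Jacobian is $1+O(e^2)$. Taylor's formula along horizontal lines gives, for $g$ supported in $O$,
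$$\mathcal L_{P_Q}(g)=\int(g-N_Q\cdot\nabla g)\,d\mathcal L_P+O(e^2\|g\|_{C^2}).$$
Take $g=\chi_Q\tilde f$ with $\tilde f=(1+b_j)f$, and sum over $Q$. The integrand becomes $(1-b_j)\tilde f-N_j\cdot\nabla\tilde f$. Since $N_j=O(e)$ on $P\cap O$, this proves (6).

*Step 2: consecutive scales.* On $U_{j+1}(4a)$ put
$$v_j=N_j-N_{j+1},\qquad\tau_j=(1-\psi_{j+1})\sigma_j+\psi_{j+1}\sigma_{j+1}.$$
Let $g$ be supported in this set, and write $g=\sum_{S\in\mathcal T_{j+1}}\chi_Sg$. After rescaling to $r_j=1$, the field $v_j$ is $O(e(S))$ in $C^2$ on the support of $\chi_Sg$.

By the first equality in (6), $(\sigma_{j+1}-\sigma_j)(\chi_Sg)$ equals $\int v_j\cdot\nabla(\chi_Sg)\,d\mathcal L_{P_S}$, up to $O(e(S)^2|g|_1)$. By the second equality, we may replace $\mathcal L_{P_S}$ by $\tau_j$ with an error of the same size. Summing over $S$ and scaling back gives
$$(\sigma_{j+1}-\sigma_j)(g)=\int v_j\cdot\nabla g\,d\tau_j+O\Big(|g|_{r_j}\sum_{S\in\mathcal T_{j+1}:\ \chi_Sg\ne0}e(S)^2\mu(S)\Big).\tag{7}$$
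Moreover $|v_j|\lesssim\varepsilon r_j$.

*Step 3: the area measure.* Define the finite positive measure
$$\sigma=\sum_{j\ge0}(\psi_j-\psi_{j+1})\sigma_j.$$
Let $Q\in\mathcal T_i$, and let $f$ be supported in $B(X_Q,2ar_i)$ with $|f|_{r_i}\le1$. Then $\psi_j=1$ on the support of $f$ for $j\le i$, so
$$\sigma(f)=\sigma_i(f)+\sum_{j\ge i}(\sigma_{j+1}-\sigma_j)(\psi_{j+1}f).$$
Apply (7) to each summand. There are three kinds of terms.

* The error terms sum to $O(\varepsilon^2r_i^m)$, by the hypothesis on $\mathcal T$.
* The term containing $\psi_{j+1}\nabla f$ is $O(\varepsilon2^{i-j}r_i^m)$. Indeed $\tau_j(B(X_Q,2ar_i))\lesssim r_i^m$, as one sees by counting cubes.
* The sets $\{\nabla\psi_{j+1}\ne0\}$ are pairwise disjoint, and on the $j$-th one $\tau_j=\sigma$. So the terms containing $f\nabla\psi_{j+1}$ sum to $O(\varepsilon\,\sigma(|f|))$.

With (6) this yields $|\sigma(f)-\mathcal L_{P_Q}(f)|\lesssim\varepsilon r_i^m+\varepsilon\sigma(|f|)$. For a nonnegative bump $f$ the last term can be absorbed. We conclude that, for all $Q\in\mathcal T$ and $f\in C_c^\infty(B(X_Q,a\ell(Q)))$,
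$$\sigma(B(X_Q,a\ell(Q)))\lesssim\ell(Q)^m,\qquad|\sigma(f)-\mathcal L_{P_Q}(f)|\lesssim\varepsilon\,\ell(Q)^m|f|_{\ell(Q)}.\tag{8}$$

*Step 4: a density for $\mu$.* Put
$$\rho(X)=\min_{Q\in\mathcal T}\big(\ell(Q)+d(X,X_Q)\big),\qquad B^X=B(X,\rho(X)/2),\qquad E_0=E\cap B(X_{Q_0},2A).$$
The function $\rho$ is positive and 1-Lipschitz.

For $X\in E_0$, take a minimizing cube, and let $Q$ be its largest ancestor in $\mathcal T$ with $\ell(Q)\le\rho(X)$. Then $\rho(X)\le3A\ell(Q)$ and $B^X\subset B(X_Q,a\ell(Q))$. Also $\operatorname{dist}(X,P_Q)\le\rho(X)/8$ if $\varepsilon$ is small. So (8) gives $\sigma(B^X)\gtrsim\rho(X)^m$. Define
$$\theta=\int_{E_0}\frac{\mathbf 1_{B^X}}{\sigma(B^X)}\,d\mu(X).$$
If $Z\in B^X$, then $\rho(X)\approx\rho(Z)$ and $d(X,Z)\le\rho(Z)$. Hence $\theta\lesssim1$, and $\int\theta^2d\sigma\lesssim\mu(Q_0)$.

*Step 5: orthogonality.* Let $Q\in\mathcal T$ be $A$-rough. By (8), we can subtract $O(\varepsilon)$ times a bump from the function in the definition of roughness so that its $\sigma$-integral vanishes. This gives $f_Q$ supported in $B(X_Q,A\ell(Q))$ with
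$$|f_Q|_{\ell(Q)}\lesssim1,\qquad\sigma(f_Q)=0,\qquad|\mu(f_Q)|\ge\ell(Q)^m/2A.$$
For $\ell(Q')\le\ell(Q)$ we have $|\sigma(f_Qf_{Q'})|\lesssim\ell(Q')^{m+1}/\ell(Q)$. So (4) applies to the functions $\ell(Q)^{-m/2}f_Q$, and
$$\sum_Q\ell(Q)^{-m}|\sigma(f_Q\theta)|^2\lesssim\mu(Q_0).$$

If $B^X$ meets the support of $f_Q$, then $d(X,X_Q)\le3A\ell(Q)$ and $\rho(X)\le4A\ell(Q)$. Summing a geometric series for each $X$ gives
$$\sum_Q|\mu(f_Q)-\sigma(f_Q\theta)|\lesssim\int_{E_0}\ \sum_{Q\in\mathcal T:\ d(X,X_Q)\le3A\ell(Q)}\frac{\rho(X)}{\ell(Q)}\,d\mu(X)\lesssim\mu(Q_0).$$
Every rough cube contributes at least $c\,\ell(Q)^m$ to one of these two sums. ∎

## 6. The estimate on flat cubes

**Proposition 10.** *There is $\delta=\delta(n,C_0,c_0)>0$ such that, if $T$ is bounded, the numbers $e(Q)^2\mathbf 1_{\{e(Q)\le\delta\}}$ are Carleson.*

*Proof.* Take $A$ from Proposition 8, and let "rough" mean $A$-rough. Put $\varepsilon=\min(\varepsilon_A,1/A)$, and fix an integer $M\ge2C_A$. Call $Q$ *flat* if $e(Q)\le\delta$, where $\delta$ is chosen below.

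For a flat cube $Q_0$, let $\mathcal T(Q_0)$ consist of the cubes $Q\subset Q_0$ whose strict ancestors $Q'\subset Q_0$ satisfy two conditions: $\sum\Omega(Q')^2\le\delta^2$, and at most $M$ of them are rough.

Let $Q_0\supset Q_1\supset\dots\supset Q_J\ni X$ be a chain of consecutive cubes in this tree. Put $z_j=e(X,\ell(Q_j))^2\approx e(Q_j)^2$. We always have $z_{j+1}\le2^{m+2}z_j$. If $e(Q_j)\le\varepsilon$ and $Q_j$ is not rough, then
$$z_{j+1}\le\tfrac34z_j+C\,\Omega(Q_j)^2.$$
So, provided that $e(Q_j)\le\varepsilon$ for all $j<J$, we obtain $\sum_{j\le J}e(Q_j)^2\le C(M)\delta^2$. Choose $\delta$ with $C(M)\delta^2\le\varepsilon^2$. Induction on $J$ then gives
$$\sum_{Q\in\mathcal T(Q_0)}e(Q)^2\mathbf 1_Q\le\varepsilon^2.\tag{9}$$

A *leaf* is a cube of the tree whose children are not in the tree. The leaves are disjoint. On each leaf, either $\sum_{Q\in\mathcal T(Q_0)}\Omega(Q)^2\mathbf 1_Q>\delta^2$, or more than $M$ rough cubes of the tree contain the leaf. By (9), Proposition 9 and Chebyshev's inequality,
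$$\sum_{S\text{ a leaf}}\mu(S)\le\tfrac12\mu(Q_0)+\delta^{-2}\sum_{Q\in\mathcal T(Q_0)}\Omega(Q)^2\mu(Q).\tag{10}$$

Fix a cube $S_0$. Start trees at its maximal flat subcubes. Then start trees at the maximal flat cubes strictly below their leaves, and continue in this way. The trees are disjoint families, and together they contain every flat subcube of $S_0$.

Let $t_i$ be the total measure of the tops at stage $i$. Then $t_0\le\mu(S_0)$. By (10) and Lemma 3, $t_{i+1}\le t_i/2+w_i$ with $\sum w_i\le C\mu(S_0)$. Hence $\sum t_i\le C\mu(S_0)$, and (9) finishes the proof. ∎

## 7. Reflectionless measures

Weak tangents of reflectionless measures are reflectionless, by Lemma 5.

**Lemma 11.** *Let $\mu$ be reflectionless and supported in $W\times\mathbb R$, where $W$ is a linear subspace. Suppose that $E$ is not invariant under right multiplication by $W\times\{0\}$. Then some weak tangent of $\mu$ is supported in $W'\times\mathbb R$ for a proper subspace $W'\subset W$.*

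*Proof.* After a left translation by an element of $W\times\mathbb R$, we have $0\notin E$ and $(w,0)\in E$ for some $w$.

Let $X_0=(x_0,t_0)$ minimize $G(x,t)=|x|^2+Lt^2$ on $E$. The minimum is at most $|w|^2$, and $E$ avoids a neighbourhood of $0$. So $x_0\ne0$ if $L$ is large. The vector $\nu=\nabla G(X_0)$ satisfies $\nu\cdot x_0=2|x_0|^2\ne0$, and
$$G(X_0\cdot D_rY)=G(X_0)+r\,\nu\cdot y+O(r^2)$$
locally uniformly in $Y$. Hence a limit $\mu'$ of $\mu_{X_0,r}$ as $r\to0$ is supported in $\{y\in W,\ \nu\cdot y\ge0\}$.

Let $\phi_r$ be the multiple of $(r-\|X\|)_+$ with $\mu'$-integral 1. By (2), for $R\ge2r$,
$$\mathcal E_{\mu'}^R(\nu\cdot x,\phi_r)=-\int_{B_R\setminus B_{2r}}(\nu\cdot y)\,\kappa(Y)\,d\mu'(Y)+O(|\nu|).$$
The error contains the pairs in $B_{2r}\times B_{2r}$, and the cost of replacing $K(X,Y)$ by $K(0,Y)$ for $Y\notin B_{2r}$.

Now $\phi_1-\phi_r$ is a test function and $\mu'$ is reflectionless. Letting $R\to\infty$ and then $r\to\infty$ gives
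$$\int_{\|Y\|\ge2}(\nu\cdot y)\,\kappa(Y)\,d\mu'(Y)<\infty.$$
The integrand is nonnegative on the support and homogeneous of degree $-m$. So if $\mu''$ is a limit of $\mu'_{0,r}$ as $r\to\infty$, then $(\nu\cdot y)\kappa(Y)=0$ on $\operatorname{supp}\mu''\setminus\{0\}$.

Suppose $\nu\cdot y>0$ at some point of this support. Then $\kappa$, and hence $d_0(0,\cdot)$, vanishes on the support near that point. This contradicts thickness. So we can take $W'=W\cap\nu^\perp$, which does not contain $x_0$. ∎

**Corollary 12.** *A reflectionless measure with $\inf_{X,r}e(X,r)>0$ has a degenerate weak tangent of the first type.*

*Proof.* Choose $W$ of least dimension such that some weak tangent $\mu'$ is supported in $W\times\mathbb R$. The lower bound on $e$ passes to $\mu'$, so $\dim W>k$.

By Lemma 11, the support of $\mu'$ is invariant under right multiplication by $W\times\{0\}$. Since $(x,t)(-x,0)=(0,t)$ and $(0,t)(w,0)=(w,t)$, it has the form $W\times F$.

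If $\eta$ did not vanish on $W$, the same invariance would give $F=\mathbb R$. This is impossible, because $W\times\mathbb R$ has Hausdorff dimension $\dim W+2>m$. ∎

## 8. Proofs of the theorems

### Theorem A, sufficiency

Suppose that $\mu$ has no degenerate weak tangent. Then $\mu$ is thick. Otherwise we are in case (P), and there are $X_j\in E$ and $r_j$ with $d_0(X_j,\cdot)\le r_j/j^2$ on $E\cap B(X_j,r_j)$. A limit of $\mu_{X_j,r_j/j}$ would then lie in a time slice.

Take $\delta$ from Proposition 10. Write $Q'\sim_LQ$ if $L^{-1}\le\ell(Q')/\ell(Q)\le L$ and $d(X_Q,X_{Q'})\le L\ell(Q)$.

**Claim.** *There is $L$ such that every $Q$ with $\Omega(Q)\le1/L$ has a flat cube $Q'\sim_LQ$.*

Suppose not, and let $Q_j$ be a counterexample for $L=j$. A limit $\mu'$ of $\mu_{X_{Q_j},\ell(Q_j)}$ is reflectionless by Lemma 5. By (3) and the continuity of $e$, it satisfies $e\ge c\delta$ at all points and scales. Corollary 12 gives a degenerate weak tangent of $\mu'$, and hence of $\mu$. This contradiction proves the claim.

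By the claim, (3) and the bound $e\lesssim1$, every cube satisfies
$$e(Q)^2\lesssim_L\Omega(Q)^2+\sum_{Q'\sim_LQ,\ Q'\text{ flat}}e(Q')^2.\tag{11}$$
The right side is Carleson by Lemma 3 and Proposition 10. This proves (1).

### Theorem A, necessity

A degenerate measure has $\beta\ge c>0$ at all points and scales.

For the first type, given $P$, take a unit vector $w\in W\cap V^\perp$. One of the points $X\cdot(\pm rw/2,0)$ of the support is at distance at least $r/2$ from $P$, and lower regularity applies.

For the second type, the part of the slice in $B(X,r)$ within $\lambda r$ of $P$ is covered by $C\lambda^{-k}$ balls of radius $\lambda r$. Its measure is therefore $O(\lambda^2r^m)$.

Now $\beta$ is lower semicontinuous under convergence of $(\mu,X,r)$. Suppose $\mu_{X_j,r_j}$ converges to a degenerate measure, and fix $u>0$. For large $j$ we have $\beta(X,r)\ge c/2$ for all $X\in E\cap B(X_j,r_j)$ and $ur_j\le r\le r_j$. For small $u$ this contradicts (1). ∎

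### Theorem B

Thickness is automatic here. Consider only the cubes $Q$ for which $B(X_Q,2\ell(Q))$ has a $\lambda/4$-hole. It suffices to prove the Claim for them, with $L=L(n,C_0,\lambda)$, since (11) then holds for these cubes.

If the Claim fails, argue as before, now allowing the measure to vary with $j$. The limit $\mu'$ is reflectionless and has $e\ge c\delta$ everywhere. The holes persist in the limit, so its support is not invariant under spatial translations. Lemma 11 with $W=\mathbb R^n$ gives a weak tangent inside a vertical plane. That tangent has $e=0$, a contradiction. ∎

### Theorem C

A subspace of $\mathbb R^{2q}$ on which the symplectic form vanishes has dimension at most $q$. So there are no degenerate measures when $k\ge q$. The Claim therefore holds with $L=L(q,C_0)$, by letting the measure vary with $j$. This gives (1).

Moreover $e(Q)^2$ is Carleson, so $\sum_{Q\ni X,\ \ell(Q)\le1}e(Q)^2<\infty$ for almost every $X$. Fix an integer $A$. For such a point $X$ there is a cube $Q_0$ such that all small cubes containing $X$ belong to the tree
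$$\Big\{Q\subset Q_0:\ \sum_{Q\subset Q'\subset Q_0}e(Q')^2\le\varepsilon_A^2\Big\}.$$
There are countably many pairs $(A,Q_0)$. So by Proposition 9, almost every $X$ lies in only finitely many $A$-rough cubes of size at most 1, for each $A$. By Lemma 7, all tangent measures at such a point have the form $c\mathcal L_P$.

Merlo's theorem [16] concerns Radon measures on a Carnot group that have positive lower and finite upper codimension one density almost everywhere. It states that, if at almost every point all tangent measures are Haar measures of codimension one homogeneous subgroups, then the measure is carried by countably many intrinsic $C^1$ hypersurfaces. For $k=2q-1$ this gives the last assertion. ∎

### The Hoffman–Jaye conjecture

In case (P) with $k=n-1$, HSDC is a Carleson packing condition on the balls in which $\mu$ is close, in a transportation distance, to a product $dx\times\nu$. We check that it excludes degenerate weak tangents, so that Theorem A applies.

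Since $m>n$, a degenerate weak tangent $\mu'$ must have support $\mathbb R^n\times F$. Put $\nu(I)=\mu'([0,1]^n\times I)$. Covering and packing by balls give $\nu((t-r^2,t+r^2))\approx r$ for $t\in F$ and $r\le1$. So $dx\times\nu$ and $\mu'$ have the same support and are both regular at small scales. Hence $\mu'=\theta\,(dx\times\nu)$ with $\theta\approx1$.

Blowing up at a Lebesgue point of $\theta$ shows that $\mu$ has a regular product measure as a weak tangent. Then some balls contain arbitrarily many consecutive generations of balls in which $\mu$ is arbitrarily close to a product. This violates HSDC. ∎
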